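# Topological invariance of the Godbillon–Vey class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Godbillon–Vey class of a codimension-one $C^2$ foliation is invariant under homeomorphisms, and more generally under leafwise homotopy equivalences. No regularity of the conjugacy is assumed. Consequently, the Godbillon–Vey signature is a topological invariant, and so is the Godbillon–Vey class of a group of $C^2$ circle diffeomorphisms.

## 1. Introduction

If a codimension-one foliation $\mathcal F$ of $M$ is defined by a form $\omega$ with $d\omega=\eta\wedge\omega$, its Godbillon–Vey class is $GV(\mathcal F)=[\eta\wedge d\eta]\in H^3(M;\mathbb R)$ [GV].

Leichtnam and Piazza [LP] study invariance properties of the Baum–Connes higher signatures [BC]. Their main example is
$$\sigma_{GV}(M,\mathcal F)=\langle L(T\mathcal F)\cup GV(\mathcal F),[M]\rangle .$$
They prove that it is a cut-and-paste invariant of foliated circle bundles, under a spectral gap hypothesis.

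A more basic question is whether this number is a topological invariant at all. The factor $L(T\mathcal F)=L(TM)$ is one, by Novikov's theorem [No]. The question for $GV$ is a classical problem of foliation theory; see [Gh1], [Gh2], [Se] and [Na, Question 28]. The best previous results known to me are these.

* $GV$ is invariant under $C^1$ conjugacies (Raby [Ra]; see also Ghys–Tsuboi [GT]).
* It is invariant under conjugacies that are absolutely continuous with absolutely continuous inverse (Hurder–Katok [HK]).
* Its extension to piecewise $C^2$ foliations is not topologically invariant (Ghys [Gh1]). Neither is its extension to $C^{1+\beta}$ foliations, $\frac12<\beta<1$ [HK].

We solve the problem in class $C^2$, which by the last item is optimal on the Hölder scale.

Manifolds have no boundary and need not be compact. Call a continuous map $\Phi:(M,\mathcal F)\to(\hat M,\hat{\mathcal F})$ a *transverse local homeomorphism* if near each point $\hat x\circ\Phi=h\circ x$, where $x,\hat x$ are transverse coordinates and $h$ is a homeomorphism between intervals.

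**Theorem A.** *Let $\mathcal F$ and $\hat{\mathcal F}$ be codimension-one foliations of class $C^2$, and let $\Phi$ be a transverse local homeomorphism. Then*
$$\Phi^*GV(\hat{\mathcal F})=GV(\mathcal F).$$
*In particular, this holds for every homeomorphism taking leaves to leaves, and for every leafwise homotopy equivalence.*

For the last sentence, note that a continuous map sending leaves into leaves has the above local form with $h$ continuous, since a leaf meets a chart in countably many plaques. If $\Psi$ is a leafwise homotopy inverse, the transverse germ of $\Psi\Phi$ is the holonomy along the track of the homotopy. Hence $h$ is locally injective.

**Corollary B.** *For closed oriented manifolds with codimension-one $C^2$ foliations, $\sigma_{GV}$ is invariant under orientation-preserving homeomorphisms taking leaves to leaves.*

This follows from Theorem A and [No].

**Corollary C.** *Two homomorphisms $\Gamma\to\mathrm{Diff}^2_+(S^1)$ that are conjugate in $\mathrm{Homeo}_+(S^1)$ have the same Godbillon–Vey class in $H^2(\Gamma;\mathbb R)$.*

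Indeed, $H_2(\Gamma;\mathbb R)$ is spanned by classes of closed surfaces, and Theorem A applies to the suspensions over them. This answers Navas's question.

**The method.** The conjugacy can be singular even when $GV\ne0$, as the boundary map between two non-conjugate cocompact Fuchsian representations shows. We prove a weaker property that suffices: on the set that carries $GV$, the transverse conjugacy and its inverse have the *same* pointwise Hölder exponent almost everywhere. To do so we zoom in on the conjugacy and obtain a random circle homeomorphism. Nonvanishing of $GV$ forces its law to be $\mathrm{PSL}_2(\mathbb R)$-invariant. The equality of exponents then comes from the fact that all ideal triangles have the same area.

Several ideas are borrowed. Localizing $GV$ on saturated sets is due to Duminy and Heitsch–Hurder [HH], and its link with expansion to Hurder and Hurder–Langevin [HL]. The zooming follows the scenery method of Furstenberg and Hochman [Ho]. The shear in §6.4 is inspired by Thurston's helical wobble [Th] and Ratner's arguments [Rt]. Section 5 adapts Bonahon's intersection form [Bo] and the coupling index of measure equivalence (compare [BFS]).

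**Notation.** For a continuous strictly increasing function $H$, put
$$\operatorname{ex}(H,x)=\lim_{r\downarrow0}\frac{\log\big(H(x+r)-H(x)\big)}{\log r}$$
when the limit exists, and write $\overline{\operatorname{ex}}$ for the upper limit. Composing $H$ on either side with increasing bi-Lipschitz maps does not change these exponents at corresponding points. In particular they make sense for circle homeomorphisms. Lebesgue measure is denoted by $|\cdot|$.

## 2. Reduction to three propositions

### 2.1. Transverse data

Passing to a double cover is injective on real cohomology. We may therefore assume that the foliations are transversely oriented and that $\Phi$ preserves the transverse orientations.

Choose regular foliated atlases [CC] with bounded, positively oriented transverse coordinates. Take the first atlas so fine that $\Phi$ maps each of its charts into a chart of the second, with the local form above holding on the whole chart.

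By Thom [T], $H_3(M;\mathbb R)$ is spanned by classes $f_*[N]$, where $N$ is a closed oriented 3-manifold. Fix such a map $f$. Triangulate $N$ so that $f$ maps the closed star of each vertex $i$ into a chart $V_i$, and order the vertices.

Let $x_i:V_i\to T_i$ be the transverse coordinate, and write $\hat x_i\circ\Phi=h_i\circ x_i$. After translating coordinates, the intervals $T_i$ have disjoint closures, and so do the intervals $h_iT_i$, in the same order. The $h_i$ then extend to a single increasing homeomorphism $h$ of $\mathbb R$. Put $T=\bigcup T_i$.

Each oriented edge $ij$ gives a transition map $g_{ij}$, with $x_j=g_{ij}\circ x_i$ on $V_i\cap V_j$. Let $\mathcal S$ be this finite set of maps, and call a composition of them a *word*. For every word $w$, both $w$ and $\hat w=hwh^{-1}$ are $C^2$ with positive derivative. A subset of $T$ is *invariant* if it is a union of orbits of $\mathcal S$.

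For $0<\alpha<\infty$, let $\Omega_\alpha$ be the set of points of $T$ having a neighbourhood $J$ such that
$$\operatorname{ex}(h,\cdot)=\alpha\ \text{ a.e. on }J,\qquad \operatorname{ex}(h^{-1},\cdot)=\alpha\ \text{ a.e. on }hJ .$$
These sets are open, invariant and pairwise disjoint, so only countably many are nonempty. Put $\Omega=\bigcup\Omega_\alpha$. The closed set $\partial\Omega$ is nowhere dense and contains every $\partial\Omega_\alpha$.

For each tetrahedron $\tau$, choose a point $p_\tau$ in the component of $\bigcap_{i\in\tau}V_i$ containing $f(\tau)$, such that no $x_i(p_\tau)$ lies in $\partial\Omega$. For $g=g_{ij}$, let $K_g=K_{ij}$ be the convex hull of the points $x_i(p_\tau)$ with $\tau\supset ij$. This is a compact interval in the domain of $g$, and $g_{ij}K_{ij}=K_{ji}$.

### 2.2. Cochains

In a formula attached to a simplex, we identify the transverse coordinates of its vertices by the maps $g_{ij}$.

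A 1-cochain $b$ is a family of functions $b_{ij}=-b_{ji}$ on the intervals $K_{ij}$. We also write $b_g$ when $g=g_{ij}$. A function $u$ on $T$ has coboundary $(\delta u)_{ij}=u_j-u_i$, where $u_i=u(x_i)$.

A triangle $\sigma=ijk$, with $i<j<k$, occurs with signs $+$ and $-$ in the boundaries of two oriented tetrahedra $\tau_+$ and $\tau_-$. Define
$$n_\sigma(x)=1_{\{x<x(p_{\tau_+})\}}-1_{\{x<x(p_{\tau_-})\}} .$$
This is the signed indicator of an interval $I_\sigma$, on which $g_{jk}g_{ij}=g_{ik}$. Since $\partial\partial\tau=0$, the sum of the $n_\sigma$ around any edge, taken with incidence signs, is zero. Hence, for all finite signed measures $\theta_{ij}$ on $K_{ij}$, $i<j$,
$$\sum_{\sigma=ijk}\int n_\sigma\,(\theta_{jk}-\theta_{ik}+\theta_{ij})=0. \tag{1}$$

The cochains
$$a_{ij}=\log g_{ij}',\qquad \hat a_{ij}=(\log \hat g_{ij}')\circ h$$
are continuous cocycles of bounded variation. For an invariant Borel set $E$, a bounded Borel 1-cochain $b$ and $c\in\{a,\hat a\}$, define the Stieltjes integral
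$$Q_E(b,c)=\sum_{\sigma=ijk}\int_E n_\sigma\, b_{ij}\,dc_{jk}.$$
It is countably additive in $E$. Moreover,
$$Q_E(\delta u,c)=0\quad\text{if $u$ is Borel and $\delta u$ is bounded on $E$.} \tag{2}$$
For bounded $u$, this is (1) with $\theta_{ij}=1_Eu_i\,dc_{ij}$. In general, truncate $u$ at $\pm R$. This does not increase $|\delta u|$, so dominated convergence applies.

**Lemma 1.** *Up to one universal sign,*
$$\langle GV(\mathcal F),f_*[N]\rangle=Q_T(a,a),\qquad \langle\Phi^*GV(\hat{\mathcal F}),f_*[N]\rangle=Q_T(\hat a,\hat a).$$

*Proof.* This is the standard Bott–Thurston formula; we recall its derivation. Using a partition of unity $(\rho_j)$ for the whole atlas, put $\varphi_i=\sum_j\rho_ja_{ij}$. On $V_i$ we may take $\omega=e^{\varphi_i}dx_i$ and $\eta=\sum_ja_{ij}\,d\rho_j$. Both $\eta-d\varphi_i$ and $d\eta$ are divisible by $dx_i$. Therefore, with derivatives taken as distributions,
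$$\eta\wedge d\eta=d(\eta\wedge d\varphi_i),\qquad \eta\wedge d\varphi_j-\eta\wedge d\varphi_i=d(-\varphi_i\,da_{ij}).$$
The Čech coboundary of $-\varphi_i\,da_{ij}$ is $a_{ij}\,da_{jk}$.

Let $F_{ijk}$ be a primitive of $a_{ij}\,da_{jk}$ in the transverse coordinate. Then the locally constant Čech cocycle $\delta F$ represents $\pm GV$. Evaluate it on each $\tau$ at $p_\tau$. The result is
$$\sum_\sigma\big(F_\sigma(p_{\tau_+})-F_\sigma(p_{\tau_-})\big)=Q_T(a,a).$$
For $\hat{\mathcal F}$, use the points $\Phi(p_\tau)$ and change variables by $h$ in the Stieltjes integrals. ∎

### 2.3. The reduction

**Proposition 1.** $Q_{\Omega_\alpha}(a,\hat a)=Q_{\Omega_\alpha}(\hat a,a)$.

**Proposition 2.** $Q_{\Omega_\alpha}(\hat a,a)=\alpha\,Q_{\Omega_\alpha}(a,a)$.

**Proposition 3.** $Q_{T\setminus\Omega}(a,a)=0$.

*Proof of Theorem A.* The transverse data, including the definition of $\Omega_\alpha$, are symmetric under exchanging $g$ with $\hat g$ and $h$ with $h^{-1}$. So Propositions 2 and 3 also hold with $a$ and $\hat a$ exchanged. Hence
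$$\alpha\,Q_{\Omega_\alpha}(a,a)=Q_{\Omega_\alpha}(\hat a,a)=Q_{\Omega_\alpha}(a,\hat a)=\alpha\,Q_{\Omega_\alpha}(\hat a,\hat a).$$
Divide by $\alpha$ and sum. The set $T\setminus\Omega$ contributes to neither side, so $Q_T(a,a)=Q_T(\hat a,\hat a)$. Now apply Lemma 1. ∎

## 3. Integration by parts: proof of Proposition 1

Write $U=\Omega_\alpha$. On each component $J$ of $U$, put $u=\log|J|$ and $\hat u=\log|hJ|$. Define cocycles on $U$ by
$$b=a-\delta u,\qquad \hat b=\hat a-\delta\hat u .$$

If $J\subset K_{ij}$, then $g_{ij}J$ is also a component of $U$. By the mean value theorem, $b_{ij}$ and $\hat b_{ij}$ each vanish somewhere on $J$. They are therefore bounded on $J$ by the variations of $a_{ij}$ and $\hat a_{ij}$ on $J$. At most two other components meet $K_{ij}$. Thus
$$\sum_J\ \sup_{J\cap K_{ij}}\big(|b_{ij}|+|\hat b_{ij}|\big)<\infty. \tag{3}$$
In particular $\delta u$ and $\delta\hat u$ are bounded. They are locally constant, so $db=da$ and $d\hat b=d\hat a$ on $U$. By (2),
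$$Q_U(a,\hat a)=\sum_\sigma\int_Un_\sigma b_{ij}\,d\hat b_{jk},$$
$$Q_U(\hat a,a)=\sum_\sigma\int_Un_\sigma \hat b_{ij}\,db_{jk}=-\sum_\sigma\int_Un_\sigma\hat b_{jk}\,db_{ij}.$$
The last equality is (1) with $\theta_{ij}=1_U\hat b_{ij}\,db_{ij}$. So we must show that
$$\sum_\sigma\int_Un_\sigma\,d(b_{ij}\hat b_{jk})=0 .$$

Integrate over each component of $U\cap I_\sigma$. By (3), the endpoint terms are absolutely summable. An endpoint is either an endpoint of $I_\sigma$ lying in $U$, or an end of a component of $U$ interior to $I_\sigma$. The terms of the first kind cancel at each $p_\tau$, because $b\cup\hat b$ is a cocycle.

We show that the terms from right ends of components sum to zero; left ends are treated in the same way. Let $Y\subset T$ be the countable invariant set of right ends. Extend $u,\hat u,b,\hat b$ to $Y$ by limits from the left. Make $Y$ a graph by joining $y\in K_{ij}$ to $g_{ij}y$. For a connected component $O$ of this graph, set
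$$\langle c,\tilde c\rangle=\sum_{\sigma=ijk}\sum_{y\in O}n_\sigma(y)\,c_{ij}(y)\,\tilde c_{jk}(y).$$
It suffices to prove that $\langle b,\hat b\rangle=0$.

Let $c$ be a summable cocycle on $O$, and let $v$ be a function with $\delta v$ bounded. Then
$$\langle c,c\rangle=\langle c,\delta v\rangle=\langle\delta v,c\rangle=0. \tag{4}$$
To see this, apply (1) to the atomic measures with weights $c_{ij}^2$, $c_{ij}v_j$ and $v_ic_{ij}$, truncating $v$ as before.

A loop based at $y\in O$ gives a word $w$ fixing $y$. The sum of $(b,\hat b)$ around the loop is $(\log w'(y),\log\hat w'(hy))$. These two numbers cannot have strictly opposite signs, since $w$ and $\hat w$ are topologically conjugate.

The loop sums thus form a subgroup of $\mathbb R^2$ that misses an open quadrant. It contains no lattice, so it lies in a line. Hence some nontrivial linear combination of $b$ and $\hat b$ is a coboundary $\delta v$ on $O$. Both cocycles are summable by (3), so (4) gives $\langle b,\hat b\rangle=0$. ∎

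## 4. Lyapunov exponents: proof of Proposition 2

### 4.1. From circulations to stationary processes

Let $\pi_{ij}$, $i<j$, be finite signed measures on $K_{ij}$. Call them a *circulation* if $\sum\int(\delta F)_{ij}\,d\pi_{ij}=0$ for every bounded Borel function $F$. We may assume that they are not all zero, since otherwise the quantities we compute with them vanish.

Reverse the negative parts by putting $\rho_{g_{ij}}=\pi_{ij}^+$ and $\rho_{g_{ji}}=(g_{ij})_*\pi_{ij}^-$. Then $\rho=\sum_g\rho_g$ equals $\sum_gg_*\rho_g$. Let $Z$ be its mass.

Consider the Markov chain that moves from $x$ to $gx$ with probability $(d\rho_g/d\rho)(x)$. It has stationary measure $\rho/Z$. We obtain a stationary process $(x_n,g_n)_{n\in\mathbb Z}$ with $x_n\in K_{g_n}$ and $x_{n+1}=g_nx_n$. From here on, the subscripts $n$ and $l$ denote time.

By Birkhoff's theorem, for every bounded 1-cochain $b$ and every invariant Borel set $E$,
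$$\sum_{i<j}\int_Eb_{ij}\,d\pi_{ij}=Z\,\mathbb E\big[1_E(x_0)\,\bar b\,\big],\qquad \bar b=\lim_{n\to\infty}\frac1n\sum_{l=0}^{n-1}b_{g_l}(x_l). \tag{5}$$
The backward averages have the same limit almost surely. Write $w_n$ for the word of the process that takes $x_0$ to $x_n$, for $n\in\mathbb Z$.

Whenever the law of $x_0$ has bounded density, Fubini's theorem gives
$$\mathbb E\big[h(x_n+r)-h(x_n-r)\big]=O(r)\qquad(r\le1), \tag{6}$$
uniformly in $n$.

Fix $\epsilon>0$ such that each $g\in\mathcal S$ is defined on the closed $\epsilon$-neighbourhood $K_g^\epsilon$ of $K_g$. Fix $C\ge1$ bounding the absolute values and the Lipschitz constants of $\log g'$ on $K_g^\epsilon$ and of $\log\hat g'$ on $hK_g^\epsilon$.

### 4.2. The first process

Take $\pi_{ij}=\sum_{k>j}n_{ijk}\,da_{jk}$, the sum being over triangles $ijk$. By (2) this is a circulation, and it has bounded densities. Let $\chi$ and $\hat\chi$ be the Birkhoff averages of $a$ and $\hat a$. Then (5) reads
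$$Q_E(a,a)=Z\,\mathbb E[1_E(x_0)\chi],\qquad Q_E(\hat a,a)=Z\,\mathbb E[1_E(x_0)\hat\chi]. \tag{7}$$

For large $n$, put $J_0=[x_0,x_0+e^{-2Cn}]$ and $J_l=w_lJ_0$ for $0\le l\le n$. These intervals are defined, and their lengths lie in $[e^{-3Cn},e^{-Cn}]$. The mean value theorem and the uniform continuity of $a$ and $\hat a$ give, almost surely,
$$\log\frac{|J_n|}{|J_0|}=n\chi+o(n),\qquad \log\frac{|hJ_n|}{|hJ_0|}=n\hat\chi+o(n).$$

Restrict to the shift-invariant event $\{x_0\in\Omega_\alpha\}$. On it, $x_0$ and $x_n$ have the same absolutely continuous law, and $h$ has exponent $\alpha$ almost everywhere for that law. Therefore
$$\frac1n\big(\log|hJ_l|-\alpha\log|J_l|\big)\to0\quad\text{in probability, for } l=0 \text{ and for } l=n .$$
Thus $\hat\chi=\alpha\chi$ almost surely on this event, and (7) proves Proposition 2. ∎

## 5. Möbius-invariant random homeomorphisms

This section does not involve foliations. Let $G=\mathrm{PSL}_2(\mathbb R)$, and let $\mathcal H$ be the group of orientation-preserving homeomorphisms of $\partial\mathbb H^2=\mathbb R\cup\{\infty\}$. Let $\mathcal H_0$ be the subgroup fixing $0$, $1$ and $\infty$. Then $\mathcal H=G\mathcal H_0=\mathcal H_0G$, with unique factorizations.

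The group $G$ acts on $\mathcal H_0$ on the right: $H\cdot g$ is the unique element of $\mathcal H_0\cap GHg$. For $H\in\mathcal H_0$, put $\Lambda(H)=\log_2H(2)>0$.

**Theorem D.** *Let $\nu$ be a $G$-invariant Borel probability measure on $\mathcal H_0$ with $\int\Lambda\,d\nu<\infty$. For $\nu$-almost every $H$ there is $\alpha\in(0,\infty)$ such that both $H$ and $H^{-1}$ have exponent $\alpha$ at Lebesgue-almost every point.*

*Proof.* Fix $o\in\mathbb H^2$. Normalize the Haar measure $dg$ so that $g\mapsto go$ sends it to hyperbolic area.

**Step 1: the dual measure.** Let $\mu=dg\times\nu$ on $\mathcal H=G\mathcal H_0$. This measure is $\sigma$-finite and left $G$-invariant. It is also right $G$-invariant, because $\nu$ is invariant and $G$ is unimodular.

Its image $\mu^*$ under inversion has the same properties. Left invariance and Fubini's theorem give $\mu^*=dg\times\nu^*$ for a measure $\nu^*$ on $\mathcal H_0$. Explicitly, $\nu^*$ is the projection of $p(g)\mu^*$, for any probability density $p$ on $G$.

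**Step 2: $\nu^*$ has mass one.** Elements of $\mathcal H$ act on geodesics and on ideal triangles through their ideal vertices. Let $\Delta$ be the triangle with vertices $0,1,\infty$, and let $\Gamma=\mathrm{PSL}_2(\mathbb Z)$. The triangles $\gamma\Delta$, $\gamma\in\Gamma$, form the Farey tessellation, with each triangle listed three times.

For any $H\in\mathcal H$, the triangles $H\gamma\Delta$ again tile $\mathbb H^2$. Their interiors are disjoint because $H$ preserves cyclic order. Their finite connected unions are ideal polygons, and these exhaust $\mathbb H^2$ because $H(\mathbb Q\cup\{\infty\})$ is dense.

Define $f_1(H)=1_{\{o\in H\Delta\}}$. Writing $H=H_0g$ with $H_0\in\mathcal H_0$, define $f_2(H)=1_{\{o\in g\Delta\}}$. Edges have zero area, so
$$\sum_{\gamma\in\Gamma} f_1(H\gamma)=\sum_{\gamma\in\Gamma} f_2(H\gamma)=3\qquad\mu^*\text{-a.e.}$$
By right invariance,
$$3\int f_1\,d\mu^*=\sum_\gamma\int f_1(H)f_2(H\gamma)\,d\mu^*=\sum_\gamma\int f_1(H\gamma^{-1})f_2(H)\,d\mu^*=3\int f_2\,d\mu^* .$$
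Since $\Delta$ has area $\pi$, the two product descriptions of $\mu^*$ give $\int f_1\,d\mu^*=\pi\,\nu^*(\mathcal H_0)$ and $\int f_2\,d\mu^*=\pi\,\nu(\mathcal H_0)$. So $\nu^*$ is a probability measure. It is $G$-invariant because $\mu^*$ is right invariant.

**Step 3: $\int\Lambda\,d\nu^*=\int\Lambda\,d\nu$.** Let $L=dx\,dy/(x-y)^2$ be the Liouville measure on geodesics. Define
$$L_\nu(A)=\int L(HA)\,d\nu(H),$$
and define $L_{\nu^*}$ similarly. Both measures are $G$-invariant. An invariant measure on geodesics that is finite on a nonempty open set is locally finite, and hence is a multiple of $L$.

For $A=(-\infty,0)\times(1,2)$ and $H\in\mathcal H_0$, we have $L(HA)=\log H(2)=\Lambda(H)L(A)$. Thus $L_\nu=(\int\Lambda\,d\nu)\,L$.

Fix a disc $B\subset\mathbb H^2$. Write $\xi\pitchfork\zeta\in B$ if the geodesics $\xi$ and $\zeta$ cross at a point of $B$. Put
$$c(H)=(L\times L)\{(\xi,\zeta):\ \xi\pitchfork H^{-1}\zeta\in B,\ \ H\xi\pitchfork\zeta\in B\}.$$
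Exchanging $\xi$ and $\zeta$ shows that $c(H^{-1})=c(H)$. Hence $\int c\,d\mu=\int c\,d\mu^*$.

Let $\vartheta(\zeta)=L\{\xi:\xi\pitchfork\zeta\in B\}$. By Crofton's formula, this is a positive constant times the length of $\zeta\cap B$. To integrate $c(gH)$, replace $\zeta$ by $g\zeta$ and integrate over $g$ first. Since $H$ preserves crossing, we get
$$\int_Gc(gH)\,dg=\operatorname{area}(B)\int\vartheta(H^{-1}\zeta)\,dL(\zeta).$$
It follows that $\int\vartheta\,dL_{\nu^*}=\int\vartheta\,dL_\nu<\infty$. So $L_{\nu^*}$ is also a multiple of $L$, and it is the same multiple. Evaluating on $A$ proves the claim.

**Step 4: exponents.** Let $d\in G$ be the map $u\mapsto u/2$. Then
$$\sum_{j=1}^n\Lambda(H\cdot d^j)=-\log_2H(2^{-n}).$$
By Birkhoff's theorem and monotonicity of $H$, the exponent $\operatorname{ex}(H,0)$ exists and lies in $(0,\infty)$ for $\nu$-almost every $H$. It is $d$-invariant, and its mean is $\int\Lambda\,d\nu$.

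The Mautner–Moore theorem [Mo] states that, in a unitary representation of $G$, a vector fixed by a hyperbolic element is fixed by $G$. Apply it to $\arctan\operatorname{ex}(\cdot,0)\in L^2(\nu)$. For each $g$ we get, almost surely,
$$\operatorname{ex}(H,g0)=\operatorname{ex}(H\cdot g,0)=\operatorname{ex}(H,0).$$
By Fubini's theorem, almost every $H$ therefore has an almost-everywhere constant exponent $\alpha(H)$.

The same argument applies to $\nu^*$, and Step 3 gives
$$\int\alpha\,d\nu=\int\alpha\,d\nu^*. \tag{8}$$
The Borel function $\alpha$ and its domain in $\mathcal H$ are invariant under $G$ on both sides. Since $\alpha$ is defined $\mu^*$-almost everywhere, $\alpha(H^{-1})$ is defined for $\nu$-almost every $H$.

Suppose that for some rational $q$ the invariant set $\{\alpha(H)<q<\alpha(H^{-1})\}$ has positive $\nu$-measure. Condition $\nu$ on this set and apply the preceding steps to the conditioned measure. Its dual is carried by $\{\alpha>q\}$, which contradicts (8). The reverse inequalities are excluded in the same way. Hence $\alpha(H)=\alpha(H^{-1})$ almost surely. ∎

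## 6. Proof of Proposition 3

Put $X=T\setminus\Omega$ and $X_0=X\cap\bigcup_gK_g$. The set $X_0$ is compact.

### 6.1. Expansion

Call a pair $(x,r)$ *$k$-good* if some word $w$, defined on $J=[x-r,x+r]$, satisfies
$$w(x)\in X_0,\qquad k^{-1}\le rw'\le k\ \text{ on }J,\qquad \sup_{hJ}\hat w'\le k\inf_{hJ}\hat w'.$$
Let $P$ be the set of $x\in X$ such that $\overline{\operatorname{ex}}(h,x)<\infty$ and
$$\lim_{k\to\infty}\limsup_{S\to\infty}\frac1S\big|\{s\in[0,S]:(x,e^{-s})\text{ is not $k$-good}\}\big|=0. \tag{9}$$

The set $P$ is Borel, since there are countably many words. It is also invariant. Indeed, if $w$ shows that $(x,r)$ is $k$-good and $r$ is small, then $wg^{-1}$ shows that $(gx,\frac12g'(x)r)$ is $4k$-good.

**Lemma 2.** *For the process of §4.2, $x_0\in P$ almost surely on the event $\{x_0\in X,\ \chi\ne0\}$. Hence $Q_{X\setminus P}(a,a)=0$.*

*Proof.* The second statement follows from the first and (7). Reversing time if necessary, we consider only the event $\{x_0\in X,\ \chi>0\}$.

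On this event $w_{-m}'(x_0)$ decays exponentially, so $D=\sum_{m\ge0}w'_{-m}(x_0)$ is finite. Let $B=[x_0-\delta,x_0+\delta]$, where $2\delta D\le\min(\epsilon,C^{-1}\log2)$. By induction on $m$, the word $w_{-m}$ is defined on $B$ and
$$\tfrac12\le w_{-m}'(y)/w'_{-m}(x_0)\le2\qquad(y\in B). \tag{10}$$
Indeed, the logarithm of this ratio has absolute value at most $C\sum_{l<m}|w_{-l}y-x_{-l}|\le2C\delta D$.

For large $m$ we have $w_{-m}B\subset[x_{-m}-m^{-2},x_{-m}+m^{-2}]$. By (6), the sum $\sum_m|hw_{-m}B|$ is therefore finite almost surely. So $\sup\hat w'_{-m}/\inf\hat w'_{-m}$ on $hB$ is bounded independently of $m$.

Let $A_k$ be the event that, with $\delta=1/k$ and for all $m\geq0$, the word $w_{-m}$ is defined on $B$, (10) holds, and this last ratio is at most $k$. The events $A_k$ increase and almost surely exhaust our event. Call $n$ a *$k$-time* if the process shifted by $n$ lies in $A_k$. By Birkhoff's theorem, the $n\ge0$ that are not $k$-times have a density $d_k$, and $d_k\to0$ almost surely.

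Put $s_n=\log w_n'(x_0)$. If $n$ is a $k$-time, apply these bounds to $w_n^{-1}$ near $x_n\in X_0$. They show that $(x_0,e^{-s})$ is $4ke^C$-good whenever
$$s-\log(2k)\in[s_n,s_n+C].$$
We have $s_0=0$, $s_{n+1}\le s_n+C$ and $s_n/n\to\chi$. So for large $S$, the intervals $[s_n,s_n+C]$ with $0\le n\le2S/\chi$ cover $[0,S]$. The scales that are not $4ke^C$-good thus have upper density at most $2Cd_k/\chi$. This proves (9).

Finally, fix $k$ with $d_k<1$. For small $r$ there is a $k$-time $n$ between $\frac2\chi\log\frac1r$ and $\frac4\chi\log\frac1r$. Then $w_n^{-1}[x_n,x_n+1/k]\subset[x_0,x_0+r]$, so
$$h(x_0+r)-h(x_0)\ge k^{-1}e^{-Cn}\min_{y\in X_0}\big(h(y+1/k)-h(y)\big).$$
Hence $\overline{\operatorname{ex}}(h,x_0)\le4C/\chi$. ∎

It remains to prove that $Q_P(a,a)=0$. **Assume from now on that $Q_P(a,a)\ne0$.**

### 6.2. The second process

We now compute $Q_P(a,a)$ using a process along which derivatives stay bounded. Lift each $g\in\mathcal S$ to $T\times\mathbb R$ by
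$$(x,t)\mapsto(gx,\ t+\log g'(x)).$$
These lifts preserve the measure $e^{-t}dx\,dt$. Over a simplex, they identify the fibre coordinates by $t_j=t_i+a_{ij}$. Define measures on $K_{jk}\times\mathbb R$ by
$$\pi_{jk}=\sum_{i<j}n_{ijk}\,\big(1_{\{t_j>0\}}-1_{\{t_i>0\}}\big)\,e^{-t_j}dx_j\,dt_j .$$
They have bounded densities and are supported in $\{|t_j|\le C\}$.

These measures form a circulation. To see this, let $F$ be bounded, and put
$$\theta_{ij}=(1_{\{t_j>0\}}-1_{\{t_i>0\}})\,F_j\,e^{-t}dx\,dt .$$
Then
$$\theta_{jk}-\theta_{ik}+\theta_{ij}=-(1_{\{t_j>0\}}-1_{\{t_i>0\}})(F_k-F_j)\,e^{-t}dx\,dt,$$
and (1) applies after integrating out $t$.

The construction of §4.1 works unchanged on $T\times\mathbb R$. It gives a new stationary process $(x_n,t_n,g_n)$, with $|t_n|\le2C$, in which $x_0$ has bounded density.

The functions $\kappa_g(x,t)=e^tg''(x)/g'(x)$ change sign when an edge is reversed, so they form a 1-cochain. Write $\kappa_l=\kappa_{g_l}(x_l,t_l)$, and let $\lambda$ be the Birkhoff average of this bounded sequence. Since $\int(1_{\{t_j>0\}}-1_{\{t_i>0\}})\,dt_j=a_{ij}$, formula (5) gives
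$$Q_P(a,a)=\sum_{j<k}\int_{P\times\mathbb R}\kappa_{jk}\,d\pi_{jk}=Z\,\mathbb E[1_P(x_0)\lambda].$$
Hence, for some $k_0$ and some choice of sign, the shift-invariant event
$$\{x_0\in P,\quad \overline{\operatorname{ex}}(h,x_0)\le k_0,\quad \pm\lambda\ge1/k_0\}$$
has positive probability. Condition on this event. The process remains stationary, and $x_0$ still has bounded density.

### 6.3. Zooming in

Define
$$h_{x,r}(u)=\frac{h(x+ru)-h(x)}{h(x+r)-h(x)}.$$
Let $\nu_S$ be the law of $h_{x_0,e^{-s}}$, where $s$ is uniform on $[0,S]$ and independent of the process. This is a measure on $C(\mathbb R)$, with the topology of locally uniform convergence.

For integers $R,m\ge1$, let $\mathcal C_{R,m}$ be the set of $H\in C(\mathbb R)$ such that $H(0)=0$, $H(1)=1$ and
$$H=\psi\circ h\circ\phi\ \text{ on }[-R,R],\qquad \phi(0)\in X_0, \tag{11}$$
for some increasing $m$-bi-Lipschitz homeomorphisms $\phi,\psi$ of $\mathbb R$. By the Arzelà–Ascoli theorem, $\mathcal C_{R,m}$ is closed, and its restrictions to $[-R,R]$ form a compact set.

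If $(x,Rr)$ is $k$-good, then $h_{x,r}\in\mathcal C_{R,m}$ for some $m$ depending only on $R$ and $k$. Indeed, take $\phi(u)=w(x+ru)$, and let $\psi$ be $\hat w^{-1}$ followed by the normalizing affine map. The derivative of $\psi$ varies by a factor of at most $k$. Also, $\psi$ maps $h\phi[0,1]$ onto $[0,1]$, and the length of $h\phi[0,1]$ is bounded above and below because $X_0$ is compact. So both maps are uniformly bi-Lipschitz. Extend them to $\mathbb R$ with slope one.

By (9) and Fatou's lemma,
$$\lim_{m\to\infty}\liminf_{S\to\infty}\nu_S(\mathcal C_{R,m})=1\quad\text{for every }R.$$
By Prokhorov's theorem, $\nu_S$ converges weakly to a probability measure $\nu$ along some sequence $S\to\infty$. Since the sets $\mathcal C_{R,m}$ are closed, $\nu$-almost every $H$ has a representation (11) for every $R$. In particular, it is strictly increasing.

We record three properties of $\nu$.

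*Affine invariance.* Precomposing $h_{x,r}$ with $u\mapsto cu$, $c>0$, and renormalizing gives $h_{x,cr}$. This changes $\nu_S$ by $O(1/S)$ in total variation. Precomposing with $u\mapsto u+c$ gives $h_{x+cr,r}$. This changes $\nu_S$ by $o(1)$, because translation is continuous in $L^1$. Both operations are continuous at strictly increasing functions, so both preserve $\nu$.

*Surjectivity.* For every $R>0$, the ratio $H(2R)/H(R)$ has the law of $H(2)$, and $H(2)>1$. The probability that this ratio tends to $1$ as $R\to\infty$ is therefore zero. Thus $H(+\infty)=+\infty$ almost surely, and similarly $H(-\infty)=-\infty$. We may now regard $\nu$ as a measure on $\mathcal H_0$.

*Finite moment.* Let $\beta(s)=\log(h(x_0+e^{-s})-h(x_0))$, a decreasing function. Then
$$\int_0^S\Lambda(h_{x_0,e^{-s}})\,ds=\int_0^S\frac{\beta(s-\log2)-\beta(s)}{\log2}\,ds\le\beta(-\log2)-\beta(S).$$
After division by $S$, the upper limit is at most $k_0$. The reverse Fatou lemma, applied to $\min(\Lambda,n)$, gives $\int\min(\Lambda,n)\,d\nu\le k_0$ for all $n$. Hence $\int\Lambda\,d\nu\le k_0$.

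### 6.4. The shear

**Lemma 3.** *The measure $\nu$ is $G$-invariant.*

*Proof.* For a tuple $\mathbf u$ of at least four distinct points of the circle, let $\mathcal L(\mathbf u)$ be the law of the $G$-orbit of $H\mathbf u$, where $H$ has law $\nu$. This law depends continuously on $\mathbf u$. For an increasing tuple $\mathbf y$ of reals, let $\operatorname{cr}(\mathbf y)$ be the vector of logarithms of the cross-ratios
$$\frac{(y_3-y_1)(y_4-y_2)}{(y_3-y_2)(y_4-y_1)}$$
of its increasing quadruples. This vector determines the $G$-orbit of $\mathbf y$.

Put $q_c(u)=u/(1-cu)$. We first claim that
$$\mathcal L(q_c\mathbf u)=\mathcal L(\mathbf u) \tag{12}$$
whenever $\mathbf u$ is an increasing tuple in $[-R,R]$, the number $c$ has the sign of $\lambda$, and $|c|$ is small in terms of $R$.

For small $r>0$, define
$$\phi_l(u)=x_l+re^{t_l}u,\qquad n=\Big\lfloor\frac{2c}{\lambda r}\Big\rfloor\le\frac{2k_0|c|}{r},\qquad \mathbf u^{(l)}=\phi_l^{-1}w_l\phi_0(\mathbf u).$$

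*The orbit of the tuple.* Since $e^{t_{l+1}}=g_l'(x_l)e^{t_l}$, Taylor's formula gives
$$\phi_{l+1}^{-1}g_l\phi_l(u)=u+\tfrac r2\big(\kappa_l+o(1)\big)u^2\qquad(r\to0).$$
The error is uniform in $l$, in the sample path, and in $|u|\le2R$. So each step fixes $0$, and for $u\ne0$ it changes $1/u$ by $-\frac r2(\kappa_l+o(1))$.

Suppose that $k_0|c|(1+\sup|\kappa_l|)\le1/(2R)$. Then, by induction, $\mathbf u^{(l)}$ is defined and lies in $[-2R,2R]$ for all $l\le n$. Moreover $\frac r2\sum_{l<n}\kappa_l\to c$ almost surely. Hence
$$\mathbf u^{(n)}\to q_c\mathbf u\quad\text{almost surely as } r\to0. \tag{13}$$

*The orbit of its image under $h$.* For $g\in\mathcal S$, the function
$$D(y,z)=\log\frac{\hat g(z)-\hat g(y)}{z-y}=\log\int_0^1\hat g'\big(y+t(z-y)\big)\,dt$$
is $C^1$ on $hK_g^\epsilon\times hK_g^\epsilon$. Applying $\hat g$ to four points of an interval $J$ changes their logarithmic cross-ratio by
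$$\int_{y_1}^{y_2}\big(\partial_1D(y,y_4)-\partial_1D(y,y_3)\big)\,dy=o(|J|),$$
uniformly as $|J|\to0$.

The map $\hat g_l$ takes $h\phi_l(\mathbf u^{(l)})$ to $h\phi_{l+1}(\mathbf u^{(l+1)})$. The first of these tuples lies in $\hat J_l=h[x_l-C'r,\,x_l+C'r]$, where $C'=2Re^{2C}$. The lengths $|\hat J_l|$ tend to zero uniformly, and by (6),
$$\mathbb E\sum_{0\le l\le2k_0|c|/r}|\hat J_l|=O(1).$$
Put $H^{(l)}=h_{x_l,\,re^{t_l}}$, which is $h\phi_l$ followed by an affine map. Summing the errors gives
$$\operatorname{cr}\big(H^{(n)}\mathbf u^{(n)}\big)-\operatorname{cr}\big(H^{(0)}\mathbf u\big)\to0\quad\text{in probability as } r\to0. \tag{14}$$

*Passing to the limit.* For fixed $r$, the random integer $n$ depends only on $\lambda$, so it is shift-invariant. By stationarity on each of its level sets, $H^{(n)}$ and $H^{(0)}$ have the same law.

Now take $r=e^{-s}$, with $s$ uniform on $[0,S]$. Since $t_0$ is bounded, this common law differs from $\nu_S$ by $O(1/S)$ in total variation. Let $S\to\infty$ along our sequence. The map $(H,\mathbf u)\mapsto\operatorname{cr}(H\mathbf u)$ is continuous at strictly increasing $H$. So (13) and (14) give (12).

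Applying (12) to the tuple $q_{-c}\mathbf u$ removes the restriction on the sign of $c$. Every element of $G$ near the identity is an affine map composed with some $q_c$, with $c$ small. Thus $\mathcal L(g\mathbf u)=\mathcal L(\mathbf u)$ for all $g$ near the identity, provided that $\infty\notin\mathbf u$.

Finally, let $\mathbf u$ be any tuple, and let $g$ range over the rotation group $\mathrm{PSO}(2)$. The continuous function $g\mapsto\mathcal L(g\mathbf u)$ is locally constant outside the finite set where $\infty\in g\mathbf u$. It is therefore constant.

For tuples containing $0,1,\infty$, the laws $\mathcal L(g\mathbf u)$ are the finite-dimensional distributions of $H\cdot g$. So $\nu$ is invariant under rotations. Rotations and affine maps generate $G$. ∎

### 6.5. Conclusion

By §6.3 and Lemma 3, Theorem D applies to $\nu$. Choose $H$ that satisfies both its conclusion, with some exponent $\alpha\in(0,\infty)$, and (11) with $R=1$.

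Bi-Lipschitz maps preserve exponents and null sets. So $h$ has exponent $\alpha$ almost everywhere on $J=\phi(-1,1)$, and $h^{-1}$ has exponent $\alpha$ almost everywhere on $hJ$. Hence $\phi(0)\in\Omega_\alpha$. This contradicts $\phi(0)\in X_0\subset T\setminus\Omega$.

Therefore $Q_P(a,a)=0$. Together with Lemma 2, this proves Proposition 3 and completes the proof of Theorem A. ∎

## References

[BC] P. Baum, A. Connes, *Leafwise homotopy equivalence and rational Pontrjagin classes*, Adv. Stud. Pure Math. 5 (1985).

[BFS] U. Bader, A. Furman, R. Sauer, *Integrable measure equivalence and rigidity of hyperbolic lattices*, Invent. Math. 194 (2013).

[Bo] F. Bonahon, *The geometry of Teichmüller space via geodesic currents*, Invent. Math. 92 (1988).

[CC] A. Candel, L. Conlon, *Foliations I*, Amer. Math. Soc., 2000.

[Gh1] É. Ghys, *Sur l'invariance topologique de la classe de Godbillon-Vey*, Ann. Inst. Fourier 37 (1987), no. 4, 59–76.

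[Gh2] É. Ghys, *L'invariant de Godbillon-Vey*, Astérisque 177–178 (1989), 155–181.

[GT] É. Ghys, T. Tsuboi, *Différentiabilité des conjugaisons entre systèmes dynamiques de dimension 1*, Ann. Inst. Fourier 38 (1988).

[GV] C. Godbillon, J. Vey, *Un invariant des feuilletages de codimension 1*, C. R. Acad. Sci. Paris 273 (1971), A92–A95.

[HH] J. Heitsch, S. Hurder, *Secondary classes, Weil measures and the geometry of foliations*, J. Differential Geom. 20 (1984).

[HK] S. Hurder, A. Katok, *Differentiability, rigidity and Godbillon-Vey classes for Anosov flows*, Publ. Math. IHÉS 72 (1990), 5–61.

[HL] S. Hurder, R. Langevin, *Dynamics and the Godbillon-Vey class of $C^1$ foliations*, arXiv:1403.0494.

[Ho] M. Hochman, *Dynamics on fractals and fractal distributions*, arXiv:1008.3731.

[LP] E. Leichtnam, P. Piazza, *Cut-and-paste on foliated bundles*, Contemp. Math. 366 (2005).

[Mo] C. C. Moore, *Ergodicity of flows on homogeneous spaces*, Amer. J. Math. 88 (1966).

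[Na] A. Navas, *Group actions on 1-manifolds: a list of very concrete open questions*, Proc. ICM 2018; arXiv:1712.06462.

[No] S. P. Novikov, *Topological invariance of rational Pontrjagin classes*, Dokl. Akad. Nauk SSSR 163 (1965).

[Ra] G. Raby, *Invariance des classes de Godbillon-Vey par $C^1$-difféomorphismes*, Ann. Inst. Fourier 38 (1988).

[Rt] M. Ratner, *Rigidity of horocycle flows*, Ann. of Math. 115 (1982).

[Se] V. Sergiescu, §18 of *W. P. Thurston and French mathematics*, arXiv:1912.03115.

[T] R. Thom, *Quelques propriétés globales des variétés différentiables*, Comment. Math. Helv. 28 (1954).

[Th] W. Thurston, *Noncobordant foliations of $S^3$*, Bull. Amer. Math. Soc. 78 (1972).
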